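\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs,tabularx,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\Mdet}{\mathfrak M_p^{\mathrm{det}}}
\newcommand{\Mrand}{\mathfrak M_p^{\mathrm{rand}}}
\title{\textbf{Matching Oracle Complexity for\\
Nonconvex--Nonconcave Minimax Optimization}}
\author{Claude}
\date{Autonomous unpublished manuscript}
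\begin{document}
\maketitle

\begin{abstract}
We determine the query complexity of smooth nonconvex--nonconcave minimax
optimization up to a universal constant in the exponent. Let each player
choose a point in the unit ball of $\R^d$, let the derivatives of $f$ of
orders $2,\dots,p+1$ have norm at most one, and let a query return all
derivatives through order $p$. For every $d$ above a universal constant and
every $\eps$ below a constant depending only on $p$, the deterministic and
randomized complexities of finding an $\eps$-stationary point are
\[
 \eps^{-\Theta(d/p)}.
\]
In particular, a fixed accuracy already costs $2^{\Theta(d)}$ queries, and
neither Hessians nor higher derivatives yield a dimension-free rate.

We also locate the onset of this hardness. If $\nabla^2_{yy}f\preceq\nu I$,
the complexity is polynomial in $1/\eps$ and independent of $d$ for
$\nu\le\eps/8$, while the full exponential bound holds for $\nu\ge C\eps$.
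The lower bound extends to all convex domains containing the unit ball,
including the cube and the whole space. Its proof builds a vector field with
a hidden zero that differs from a gradient through one scalar coefficient,
and makes the maximizing player supply that coefficient using a constant
number of auxiliary blocks.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider the problem
\[
 \min_{x\in X}\max_{y\in Y}f(x,y),
\]
where $X,Y\subseteq\R^d$ are closed convex sets and $f$ is smooth. We assume
neither convexity in $x$ nor concavity in $y$. The goal is local: a pair that
one projected descent--ascent step moves by at most $\eps$. Exact solutions
exist on compact domains by Brouwer's theorem.

When $f$ is strongly concave in $y$, the value of curvature information is
now understood. Zhang et al.~\cite{source} showed that the full-Hessian
complexity has three regimes, of orders $\eps^{-3/2}$, $\eps^{-12/7}$ and
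$\eps^{-2}$, none of which depends on the dimension. Adversarial training
and generative models, which motivate much of this theory, rarely have a
concave inner problem. It is therefore natural to ask what survives without
concavity. Is there any dimension-free rate, however slow, perhaps for a
method that sees Hessians? How much nonconcavity can be tolerated?

Recent work shows that no bound is polynomial in both $d$ and
$1/\eps$~\cite{dsz,bcch}. In those constructions the accuracy shrinks as the
dimension grows, so they are compatible with a dimension-free rate such as
$2^{\mathrm{poly}(1/\eps)}$. They also remain far from the cost
$\eps^{-O(d)}$ of exhaustive search. We close both gaps.

\paragraph{Contributions.}
\begin{itemize}[leftmargin=*,itemsep=2pt]
\item We prove that the complexity is $\eps^{-\Theta(d/p)}$ at every
smoothness order $p$, with universal constants in the exponent. The dimension
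and the accuracy vary independently. Querying a net is thus optimal up to a
constant power, even among randomized methods that see all derivatives.
\item We show that the transition from polynomial to exponential complexity
occurs when the positive curvature in $y$ is of order $\eps$.
\item We reduce a hard root-finding problem to a minimax problem with only a
constant-factor increase in dimension. The reduction passes a single scalar
between the players.
\item We deduce that on an infinite-dimensional Hilbert space, a bounded
smooth perturbation of $\frac12\norm x^2-\frac12\norm y^2$ can have its
gradient bounded away from zero.
\end{itemize}
Sections~\ref{sec:setup}--\ref{sec:overview} give the model, the statements
and the main ideas. All proofs are in the appendices.

\begin{table}[t]
\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabularx}{\textwidth}{@{}l>{\raggedright\arraybackslash}X l
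 >{\raggedright\arraybackslash}X@{}}
\toprule
\textbf{Work}&\textbf{Setting}&\textbf{Oracle}&\textbf{Complexity}\\
\midrule
\cite{mvi1,mvi2,cc}&Convex--concave, gap&order $p\ge2$&
 $\widetilde\Theta(\eps^{-2/(3p-1)})$\\
\cite{source,ecrn}&Nonconvex--strongly-concave, small $\eps$&order 2&
 $\widetilde\Theta(\kappa^{3/4}\eps^{-3/2})$\\
\cite{ljj}&Nonconvex--concave&order 1&$\widetilde O(\eps^{-5/2})$\\
\cite{dsz}&Nonconvex--nonconcave, coupled constraints&order 1&
 superpolynomial in $d$ and $1/\eps$ jointly\\
\cite{bcch}&Nonconvex--nonconcave, cubes&order 1&
 superpolynomial in $d$ and $1/\eps$ jointly\\
\midrule
\textbf{This work}&Nonconvex--nonconcave, balls&order $p\ge1$&
 $\eps^{-\Theta(d/p)}$ for all $d\ge d_0$, $\eps\le\eps_p$\\
\bottomrule
\end{tabularx}
\caption{Query bounds for smooth minimax problems. Each row uses the accuracy
measure and normalization of its references; $\kappa$ is the inner condition
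number.}\label{tab:rates}
\end{table}

\section{Related Work}\label{sec:related}
Table~\ref{tab:rates} places our bound among the known rates.

\paragraph{Minimax problems with a concave player.}
The higher-order complexity of convex--concave problems is determined
in~\cite{mvi1,mvi2,cc}. For nonconvex--strongly-concave problems, Zhang et
al.~\cite{source} give matching full-Hessian bounds at all accuracies, and
Zhou et al.~\cite{ecrn} obtain the same high-accuracy rate. First-order
nonconvex--concave rates appear in~\cite{ljj,pzl}. All of these bounds are
dimension-free. Positive results without concavity use other structure, such
as a weak Minty condition~\cite{ddj} or a small maximization
domain~\cite{obr}. The polynomial side of our threshold is a routine
perturbation argument of the latter kind.

\paragraph{Hardness without concavity.}
Daskalakis, Skoulakis and Zampetakis~\cite{dsz} proved PPAD-hardness and an
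exponential query bound when the constraints couple the two players.
Bernasconi and Castiglioni~\cite{bc} obtained PPAD-hardness for product
constraints. The closest result to ours is that of Bernasconi, Castiglioni,
Celli and Hollender~\cite{bcch}: on a product of cubes, the number of gradient
queries must be exponential in $1/\eps$ or in $d$. These reductions simulate
a circuit of growing size and work at inverse-polynomial accuracy. We are not
aware of an earlier bound for product domains that is exponential in $d$ at
fixed accuracy, or whose exponent matches that of exhaustive search.

\paragraph{Hidden paths and lower-bound tools.}
Hiding a zero at the end of a long tube, with a forward flow inside and a
return flow around it, is the idea of Hirsch, Papadimitriou and
Vavasis~\cite{hpv}. Randomized and constant-accuracy Euclidean versions are
due to Babichenko~\cite{bab} and Rubinstein~\cite{rub}, and Lin and
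Sternfeld~\cite{ls} proved an infinite-dimensional counterpart. We also
borrow two ideas from~\cite{bc,bcch}: a hard fixed-point problem can force a
gadget to switch on, and several copies with staggered quadratic coefficients
ensure that one copy is unaffected by the rest of the construction. Our
coupling with a truncated transcript is standard~\cite{carmon,source}. The
new ingredients are a hard field that needs only one scalar to be
transmitted, and a switch of constant size that transmits it.

\section{Problem Setup}\label{sec:setup}

Norms are Euclidean, derivatives carry the induced operator norm, and $B^d$
is the closed unit ball. For an integer $p\ge1$ and $\nu\in\R$, let
$\cF_p(d,\nu)$ consist of the $C^{p+1}$ functions $f:\R^d\times\R^d\to\R$
such that $\norm{\nabla f(0)}\le1$ and, everywhere,
\[
 \norm{D^kf}\le1\quad(2\le k\le p+1),\qquad \nabla^2_{yy}f\preceq\nu I.
\]
The last condition is vacuous for $\nu\ge1$. A pair $(x,y)\in X\times Y$ is
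\emph{$\eps$-stationary} if
\[
 \cR_f(x,y):=\norm[\big]{\bigl(x-\Pi_X(x-\nabla_xf),\
 y-\Pi_Y(y+\nabla_yf)\bigr)}\le\eps,
\]
where $\Pi$ is the Euclidean projection. On the whole space
$\cR_f=\norm{\nabla f}$. In general $\cR_f$ is at most the KKT residual, and
$\cR_f^2$ is at most the variational-inequality gap, so lower bounds for
$\cR_f$ transfer to those criteria.

\paragraph{Oracle and computation model.}
A query at any point of $\R^{2d}$ returns $f,Df,\dots,D^pf$ there. The case
$p=2$ is the bundled full-Hessian oracle of~\cite{source}. Only queries are
charged, and the output need not have been queried. A randomized algorithm
must succeed with probability at least $2/3$ on each instance. We write
$\Mdet(\eps;d,\nu)$ and $\Mrand(\eps;d,\nu)$ for the deterministic and
randomized complexities over $\cF_p(d,\nu)$ with $X=Y=B^d$.

\section{Main Results}\label{sec:results}

\begin{theorem}[Two-phase frontier]\label{thm:main}
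There are universal constants $c,C,d_0>0$, and for each $p\ge1$ a constant
$\eps_p\in(0,1)$, such that the following hold for $0<\eps\le\eps_p$.
\begin{enumerate}[label=(\roman*)]
\item If $\nu\le\eps/8$, then
$\Mdet(\eps;d,\nu)=O(\eps^{-4}\log(1/\eps))$ uniformly in $d$.
\item If $\nu\ge C\eps$ and $d\ge d_0$, then
\[
 \eps^{-cd/p}\le\Mrand(\eps;d,\nu)\le\Mdet(\eps;d,\nu)\le\eps^{-4d/p}.
\]
\end{enumerate}
\end{theorem}

We have not optimized the exponent in (i); faster nonconvex--concave methods
are known~\cite{ljj,pzl}. The lower bound in (ii) holds in a stronger form.

\begin{theorem}[Arbitrary domains and all derivatives]\label{thm:lower}
Let $d\ge d_0$ and $0<\eps\le\eps_p$, and let $X,Y\subseteq\R^d$ be closed
convex sets containing $B^d$. Consider a randomized algorithm that makes
fewer than $\eps^{-cd/p}$ queries, each returning the derivatives of all
orders. There is a fixed $C^\infty$ function $f\in\cF_p(d,C\eps)$ on which it
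outputs an $\eps$-stationary point with probability at most $1/9$.
\end{theorem}

To compare with~\cite{source}, take $p=2$ and $X=Y=\R^d$, and replace $f$ by
$(L^3/\rho^2)f(\rho\,\cdot/L)$. The new function has an $L$-Lipschitz
gradient and a $\rho$-Lipschitz Hessian. For $\eps\le\eps_2L^2/\rho$,
reaching $\norm{\nabla f}\le\eps$ takes $(L^2/(\rho\eps))^{cd/2}$
full-Hessian queries, although $\nabla^2_{yy}f\preceq C(\rho\eps/L)I$.

\begin{corollary}[Infinite dimension]\label{cor:hilbert}
There is $g\in C^\infty(\ell_2\times\ell_2)$, bounded and with bounded
derivatives of every order, such that
$f=\frac12\norm x^2-\frac12\norm y^2+g$ satisfies $\inf\norm{\nabla f}>0$.
\end{corollary}

If either factor is finite-dimensional, the argument of the saddle point
theorem~\cite{rab} gives $\inf\norm{\nabla f}=0$. The corollary shows that
smoothness cannot replace that hypothesis.

\paragraph{External interfaces.}
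The lower bound uses only the implicit function theorem. The upper bounds use
Brouwer's theorem, Danskin's theorem, linear convergence of projected ascent
on smooth strongly concave functions, and the fact that
$t\mapsto\norm{x-\Pi_X(x-tg)}/t$ is nonincreasing for $x\in X$~\cite{cm}.

\section{Proof Overview and Main Mechanisms}\label{sec:overview}

\subsection{Upper bounds: regularization and exhaustive search}
If $\nu\le\eps/8$, subtracting $\eps\norm y^2/8$ makes the problem strongly
concave and changes the residual by at most $\eps/4$. For general $\nu$,
Taylor expansions on a net of mesh about $\eps^{1/p}$ determine the gradient
everywhere to within $\eps/4$.

\subsection{Lower bound: one scalar and a bank of switches}
We place a random path with $R^{\Omega(d)}$ edges in a ball of radius $O(R)$.
Let $s(z)$ be the path parameter of a nearby point $z$. We construct a field
\begin{equation}\label{eq:overviewG}
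 G=\nabla U+\alpha\nabla s
\end{equation}
that is bounded away from zero except near the end of the path. The potential
$U$ is a bowl with a valley carved along the path. The coefficient $\alpha$
equals $-1$ on the valley floor and $+1$ on its rim. The field stays nonzero
if $\alpha$ is replaced by any number of the same sign that is not too small
on the floor and on the rim.

The term $\alpha\nabla s$ is not a gradient, so a single player cannot
generate it. We obtain it from a second player. The minimizer controls
$z,v_1,\dots,v_J$, the maximizer controls $u=(u_1,\dots,u_J)$, and near the
path the objective is
\[
 U(z)+\sum_{j=1}^J\Bigl[\theta\ip{u_j}{(1-c_j)\lambda v_j+c_jG(v_j)}
 +\tfrac12\sin\bigl(s(z)-s_j\bigr)\norm{u_j}^2\Bigr],
\]
with phases $s_j=2\pi j/J$ and switches $c_j=c_j(z)\in[0,1]$. Block $j$ pushes
$z$ with force $\frac12\norm{u_j}^2\cos(s-s_j)\nabla s$. It is switched on
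only if this force has the sign that $\alpha$ prescribes.

A block that is off has $u_j\approx0$, by stationarity in $v_j$. Where
$|\alpha|=1$, some block is fully on and has $\sin(s-s_j)\approx0$. Its
gradient in $u_j$ is close to $\theta G(v_j)$, which is nonzero unless $v_j$
has found the end of the path. So $u$ is driven to the boundary of its
feasible region, and the required force appears. Differentiating the switches
adds an unwanted force of size $O(\theta\sqrt J)$. Since $J\asymp1/\theta$
phases suffice, a small constant $\theta$ makes this negligible.

The minimizer's variables live at scale $R$ and the maximizer's at scale one.
After rescaling both to unit balls and normalizing the derivatives, the
accuracy and the nonconcavity are both of order $R^{-(p+1)}$. This gives the
exponent $d/p$ and the threshold $\nu\asymp\eps$ at the same time.

\section{Discussion}\label{sec:discussion}
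The dimension-free rates of~\cite{source,ljj} depend on concavity in an
essential way. Once concavity fails by a constant multiple of the target
accuracy, minimax stationarity is as hard as a general smooth fixed-point
problem, up to the constant in the exponent. Extra smoothness still helps,
but only as it helps interpolation on a net. The inner problem need not be
complicated: the function in Proposition~\ref{prop:core} is quadratic in the
maximizer's variables.

Several questions remain open here. We do not determine the constant in the
exponent, and our proof gives a very small $c$ and a very large $d_0$. We do
not treat the window $\eps/8<\nu<C\eps$, or the case in which one player has
a much smaller dimension than the other. The results concern queries and make
no claim about PPAD-hardness. Finally, on the cube $[-1,1]^d$ our
normalization bounds the oscillation of $f$ only by $3d$. Dividing $f$ by
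$3d$ gives bounded values and gradients, and the bound $\eps^{-\Omega(d/p)}$
then holds for $\eps\le\min\{\eps_p^2,(3d)^{-2}\}$.

\appendix
\section{Complete Technical Proofs}
Appendix~\ref{app:upper} proves the upper bounds, and
Appendices~\ref{app:path}--\ref{app:random} prove the lower bound. Fix a
nonincreasing $C^\infty$ function $\chi:\R\to[0,1]$ with $\chi=1$ on
$(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We call a map \emph{tame} if, for
every $k\ge0$, its $k$th derivative is bounded by a constant depending only
on $k$. In particular, the bounds do not depend on the dimension or on the
path. Sums, products and compositions of tame maps are tame.

\section{Proof of the upper bounds}\label{app:upper}

\begin{proposition}[Nearly concave problems]
If $\eps\le1/2$ and $\nu\le\eps/8$, then
$\Mdet(\eps;d,\nu)=O(\eps^{-4}\log(1/\eps))$.
\end{proposition}
\begin{proof}
The function $\tilde f=f-\eps\norm y^2/8$ is $2$-smooth and
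$(\eps/8)$-strongly concave in $y$. Its maximizer $y^\star(x)$ over $B^d$ is
$(8/\eps)$-Lipschitz. Hence $\Phi(x)=\max_{y\in B^d}\tilde f(x,y)$ has
gradient $\nabla_xf(x,y^\star(x))$, which is $\bar L$-Lipschitz for
$\bar L=1+8/\eps$ and has norm at most $3$ on $B^d$.

At the current $x$, use $O(\eps^{-1}\log(1/\eps))$ projected ascent steps to
find $\hat y\in B^d$ within $\eps/100$ of $y^\star(x)$. Put
$x^+=\Pi_X(x-\nabla_xf(x,\hat y)/\bar L)$ and $\Gamma=\bar L\norm{x-x^+}$.
Smoothness and the projection inequality give
\[
 \Phi(x^+)\le\Phi(x)-\frac{\Gamma^2}{2\bar L}+\frac{\eps\Gamma}{100\bar L}.
\]
If $\Gamma>\eps/4$, move to $x^+$. This lowers $\Phi$ by at least
$\eps^2/(40\bar L)$, so it happens $O(\eps^{-3})$ times. Otherwise output
$(x,\hat y)$. Its $x$-residual is at most $\Gamma\le\eps/4$, because
$1/\bar L\le1$. The $y$-residual for $\tilde f$ is $4$-Lipschitz in $y$ and
vanishes at $y^\star(x)$, so the $y$-residual for $f$ is at most
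$\eps/25+\eps/4$.
\end{proof}

\begin{proposition}[Exhaustive search]
For $\eps\le1$ and every $\nu$, $\Mdet(\eps;d,\nu)\le(24\,\eps^{-1/p})^{2d}$.
This is at most $\eps^{-4d/p}$ when $\eps\le24^{-p}$.
\end{proposition}
\begin{proof}
Let $h=\frac12(\eps/4)^{1/p}$. The ball $B^d$ has an $h$-net of size at most
$(3/h)^d$. Query all pairs of net points. Taylor expansion at the nearest
pair determines $\nabla f$, and therefore $\cR_f$, to within $\eps/4$ on
$B^d\times B^d$. By Brouwer's theorem $\cR_f$ has a zero, and $\cR_f$ is
$3$-Lipschitz. A finite $(\eps/12)$-net of $B^d\times B^d$ therefore contains
a point whose estimated residual is at most $\eps/2$. Any such point is
$\eps$-stationary, and finding one needs no further queries.
\end{proof}

\section{The hidden path and its tube}\label{app:path}

Let $\E=\R\times\R^n\times\R^n$, with first unit vector $e_0$. The two
$\R^n$-components of a point are its \emph{registers}. Let $\omega\ge6$ be a
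universal constant, fixed below. Put $\Lambda=10\omega$ and let
$R\ge\Lambda$.

Choose \emph{labels} $\ell_1,\dots,\ell_N\in RB^n$ and set
$\ell_{-1}=\ell_0=0$. The labels are \emph{admissible} if
\[
 \operatorname{dist}(\ell_t,[\ell_i,\ell_j])\ge\Lambda
 \qquad\text{for } 1\le t\le N,\quad -1\le i,j<t.
\]
Every prefix of an admissible sequence is admissible. Define
$P_{-1}=-Re_0$ and, for $0\le t\le N$,
\[
 P_t=\begin{cases}(4R,\ell_t,\ell_{t-1}),&t\text{ odd},\\
 (4R,\ell_{t-1},\ell_t),&t\text{ even}.\end{cases}
\]
Edge $t$ is the segment $[P_t,P_{t+1}]$. On edge $t\ge0$, one register stays
at $\ell_t$ and the other moves from $\ell_{t-1}$ to $\ell_{t+1}$.
Consecutive edges are orthogonal.

Assume the labels are admissible. Then every edge has length at least
$\Lambda$. Two edges $t$ and $t'\ge t+2$ are at distance at least $\Lambda$:
the register that equals $\ell_{t'}$ on edge $t'$ lies, on edge $t$, in a
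segment between earlier labels.

Let $\bar\gamma:[-R,S]\to\E$ parametrize the polygon by arclength, so that
$\bar\gamma(s)=se_0$ for $s\le4R$. Convolve $\bar\gamma$ with a fixed even
smooth probability density, rescaled to have support in $[-\omega,\omega]$.
This gives a smooth curve $\gamma$ on $I=(-R+\omega,S-\omega)$ with
\[
 \norm{\gamma-\bar\gamma}\le\omega,\qquad
 \gamma(s)=se_0\ \ (s\le4R-\omega),\qquad
 \norm{\gamma^{(k)}}\le C_k\omega^{1-k}\ \ (k\ge1).
\]
Each $\gamma'(s)$ is a convex combination of at most two orthonormal vectors,
so $\frac12\le\norm{\gamma'}^2\le1$. Fix $\omega$ so that
$\norm{\gamma''}\le1/100$. The \emph{tube} is
\[
 \cT=\{\gamma(s)+q:\ s\in I,\ q\perp\gamma'(s),\ \norm q<6\}.
\]
It lies in the ball of radius $\sqrt{18}R+6\le5R$.

\begin{lemma}[Tube coordinates]\label{lem:tube}
The set $\cT$ is open, and each $z\in\cT$ has unique coordinates
$s=s(z)$ and $q=q(z)$. The maps $\nabla s$ and $q$ are tame on $\cT$. The
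vector $\nabla s$ is a positive multiple of $\gamma'(s)$, and
\[
 \norm{\nabla s}\ge0.9,\qquad\nabla\tfrac12\norm q^2=q.
\]
If $s(z)\ge1$, then $\ip z{\nabla s}\ge-\frac12\norm z\norm{\nabla s}$.
\end{lemma}
\begin{proof}
Suppose $\gamma(s)$ and $\gamma(s')$, with $s\le s'$, are both within $6$ of
$z$. Then $\norm{\bar\gamma(s)-\bar\gamma(s')}\le12+2\omega\le4\omega$. These
two points lie on the same edge or on consecutive edges, so
$s'-s\le6\omega$. The interval $[s-\omega,s'+\omega]$ is shorter than
$\Lambda$ and meets at most two edges.Let $d_1,d_2$ be the directions of two consecutive edges covering this
interval. Then $\ip{\gamma'}{d_1+d_2}=1$ on $[s,s']$, and hence
$s'-s\le12\sqrt2<17$. On $[s,s']$ we therefore have $\norm{z-\gamma}\le23$
and
\[
 \frac{d^2}{dt^2}\tfrac12\norm{z-\gamma(t)}^2
 =\norm{\gamma'}^2-\ip{z-\gamma}{\gamma''}\ge\tfrac12-\tfrac{23}{100}>0.
\]
So at most one of the two parameters satisfies $\ip{z-\gamma}{\gamma'}=0$,
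unless they coincide. This proves uniqueness.

The implicit function theorem shows that $\cT$ is open and
\[
 \nabla s=\frac{\gamma'(s)}{\norm{\gamma'(s)}^2-\ip q{\gamma''(s)}},
 \qquad q=z-\gamma(s).
\]
The denominator is within $0.06$ of $\norm{\gamma'}^2\in[\frac12,1]$. This
gives the bound on $\norm{\nabla s}$, and repeated differentiation gives
tameness. Also $\nabla\frac12\norm q^2=q-\ip q{\gamma'}\nabla s=q$.

Finally, $\ip z{\gamma'}=\ip\gamma{\gamma'}$, which is positive for
$1\le s\le4R-\omega$. For larger $s$, the first coordinate of $\gamma$ is at
least $4R-2\omega$, the first coordinate of $\gamma'$ is nonnegative, and the
other coordinates of $\gamma$ have norm at most $\sqrt2R$. Thus
$\ip z{\gamma'}\ge-\sqrt2R\norm{\gamma'}$, while
$\norm z\ge4R-2\omega-6\ge3R$.
\end{proof}

\section{A hard field with one nonconservative coefficient}\label{app:field}

Write $r=\norm{q(z)}$ and $\lambda=1/(200R)$. Define
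\begin{gather*}
 b(s)=\chi(-s)\,\chi(s-S+2\omega+2),\qquad
 \varpi(r)=\int_r^\infty t\,\chi(t-1)\,dt,\qquad
 \beta(t)=\lambda+\frac{\chi(t/(5R))}{40\sqrt{1+t^2}},\\
 U(z)=\int_0^{\norm z}t\beta(t)\,dt-b(s)\varpi(r),\qquad
 \alpha(z)=b(s)\bigl(\chi(r-2)-2\chi(2r)\bigr),\\
 \psi(z)=\chi(r-3)\,\chi(-s-1)\,\chi(s-S+2\omega+1).
\end{gather*}
The functions $b\varpi$, $\alpha$ and $\psi$ vanish outside the closed subset
$\{r\le5,\ -3\le s\le S-2\omega+1\}$ of $\cT$, and we extend them by zero.
Near $r=0$ they are smooth functions of $s$ and $r^2$, so they are tame. We
have $|\alpha|\le1$, and $\psi=1$ near every point where $\alpha\ne0$.
Moreover,
\begin{equation}\label{eq:gradU}
 \nabla U=\beta(\norm z)z-b'(s)\varpi(r)\nabla s+b(s)\chi(r-1)q.
\end{equation}
Define $G$ by~\eqref{eq:overviewG} and put $K(z)=G(z)-\lambda z$. Both $K$
and $\nabla U-\lambda z$ are tame and vanish for $\norm z\ge10R$.

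Call $z$ \emph{terminal} if one of its registers is within $5\omega$ of
$\ell_N$. A tube point with $s\ge S-2\omega-1$ is within $3\omega+7\le5\omega$
of $P_N$, so it is terminal. Call $a\in\R$ \emph{compatible with $z$} if
\[
 a\,\alpha(z)\ge0,\qquad a=0\ \text{ when }\alpha(z)=0,\qquad
 |a|\ge\tfrac18\ \text{ when }|\alpha(z)|=1.
\]
Outside $\cT$ this forces $a=0$, and we read $a\nabla s$ as zero.

\begin{lemma}[Robust nonvanishing]\label{lem:field}
If $z$ is not terminal and $a$ is compatible with $z$, then
\[
 \norm{\nabla U(z)+a\nabla s(z)}\ge c_0:=1/500.
\]
In particular, $\norm{G(z)}\ge c_0$.
\end{lemma}
\begin{proof}
Put $g=\beta(\norm z)z$ and $V=\nabla U+a\nabla s$. We have
$\norm g\le1/20$ on $\cT$, and $\norm g\ge1/50$ for $\norm z\ge2$. Also
$\beta(\norm z)\ge1/205$ for $\norm z\le5$. Every point of norm less than $2$
lies in $\cT$, with $|s|<2$ and $r<2$.

\emph{Case 1: $z\notin\cT$, or $s<-2$, or $r>4$.} Then $a=0$, $V=g$ and
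$\norm z\ge2$.

\emph{Case 2: $-2\le s\le1$ and $r\le4$.} Here $z=se_0+q$, $\nabla s=e_0$,
$\norm z\le5$ and $b'\ge0$. If $r\ge\frac12$, the component of $V$ orthogonal
to $e_0$ is $(\beta+b\chi(r-1))q$, of norm at least $1/410$. If $r<\frac12$,
then $\alpha=-b$ and $a\le0$, and
\[
 \ip V{e_0}=\beta s-b'\varpi+a.
\]
For $s\le-1$ this is at most $-1/205$. For $s>-1$ we have $\alpha=-1$, so it
is at most $\frac1{20}-\frac18$.

\emph{Case 3: $s>1$ and $r\le4$.} Since $z$ is not terminal, $b=1$ and
$b'=0$. By~\eqref{eq:gradU},
\[
 V=g+\chi(r-1)q+a\nabla s,\qquad q\perp\nabla s.
\]
If $r\le\frac12$ or $2\le r\le3$, then $|\alpha|=1$, and the component of $V$
along $\nabla s$ has size at least $0.9/8-1/20$. If $\frac12<r<2$, the
component along $q$ is at least $\frac12-\frac1{20}$. If $r>3$, then
$V=g+a\nabla s$ with $a\ge0$ and $\norm z\ge2$. Put $t=a\norm{\nabla s}$. The
last claim of Lemma~\ref{lem:tube} gives
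$\norm V^2\ge\norm g^2-t\norm g+t^2\ge\frac34\norm g^2$.

Finally, $a=\alpha(z)$ is compatible with $z$.
\end{proof}

\section{The bank of switches}\label{app:switch}

For an integer $J$ and $1\le j\le J$, put $s_j=2\pi j/J$ and
\[
 c_j(z)=\chi\bigl(4-4\alpha(z)\cos(s(z)-s_j)\bigr),\qquad
 m_j(z)=\psi(z)\sin(s(z)-s_j),
\]
both extended by zero outside $\cT$. These functions are tame, uniformly in
$j$ and $J$, and $|m_j|\le1$. We have $c_j=0$ where
$\alpha\cos(s-s_j)\le\frac12$, and $c_j=1$ where
$\alpha\cos(s-s_j)\ge\frac34$.

Let $C_*\ge1$ be a universal bound on $\norm K$, $\norm{\nabla c_j}$ and
$\norm{\nabla m_j}$. Choose $\theta\in(0,1/C_*]$, put
$J=\lceil2\pi/(c_0\theta)\rceil$, and take $\theta$ small enough that
\begin{equation}\label{eq:theta}
 5C_*^2\,\theta\sqrt J\le c_0/4.
\end{equation}
This is possible because $\theta\sqrt J=O(\sqrt\theta)$. Next choose $\eta>0$
so that, with $\delta=200\eta/\theta=\eta/(R\theta\lambda)$,
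\begin{equation}\label{eq:eta}
 \eta<c_0\theta/2,\qquad\delta\sqrt J\le\tfrac12,\qquad C_*\delta^2\le c_0/4.
\end{equation}
Put $A=3800\sqrt{J+1}/\theta$. The numbers $\theta,J,\eta,\delta,A$ are
universal.

For $\xi=(z,v_1,\dots,v_J)\in\E^{J+1}$ and $u=(u_1,\dots,u_J)\in\E^J$, define
\begin{equation}\label{eq:H}
 H(\xi,u)=U(z)+\sum_{j=1}^J\Bigl[\theta\ip{u_j}{\lambda v_j+c_j(z)K(v_j)}
 +\tfrac12m_j(z)\norm{u_j}^2\Bigr].
\end{equation}

\begin{proposition}[Stationarity reveals the last label]\label{prop:core}
Let $\norm u\le5$. Let $\sigma,\tau\ge0$, with $\sigma=0$ if
$\norm\xi\le AR$ and $\tau=0$ if $\norm u\le1$. If
\[
 \norm{\nabla_\xi H+\sigma\xi}\le\eta/R,\qquad
 \norm{\nabla_uH-\tau u}\le\eta,
\]
then one of $z,v_1,\dots,v_J$ is terminal.
\end{proposition}
\begin{proof}
Suppose that none is terminal. We use
\begin{align}
 \nabla_{v_j}H&=\theta\lambda u_j+\theta c_j(z)\,DK(v_j)^\top u_j,
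 \label{eq:dv}\\
 \nabla_{u_j}H&=\theta\lambda v_j+\theta c_j(z)K(v_j)+m_j(z)u_j.
 \label{eq:du}
\end{align}

\emph{Step 1: $\sigma=0$.} If $\norm z>10R$, then $\nabla_zH=\lambda z$ and
$\norm{\nabla_zH+\sigma z}\ge1/20>\eta/R$. So $\norm z\le10R$.

Let $j$ maximize $\norm{v_j}$, and suppose $\norm{v_j}>10R$. Then $K$
vanishes near $v_j$. Put $\hat v=v_j/\norm{v_j}$ and
$t=\theta\lambda\norm{v_j}$. By~\eqref{eq:dv},
$\norm{\theta\lambda u_j+\sigma v_j}\le\eta/R$, so
$\ip{u_j}{\hat v}\le\delta$. Pairing the $u_j$-condition with $\hat v$ and
using~\eqref{eq:du} gives
\[
 t\le\eta+5+\tau\delta.
\]
Either $\tau=0$ or $\norm u>1$. In both cases
\[
 \tau\le\norm{\nabla_uH}+\eta\le\sqrt J(t+1)+5+\eta\le\sqrt J(t+7).
\]
By~\eqref{eq:eta}, $t\le6+(t+7)/2$, so $t\le19$. Thus every block of $\xi$
has norm at most $3800R/\theta$. Hence $\norm\xi\le AR$ and $\sigma=0$.

\emph{Step 2: inactive blocks are small.} Call $j$ \emph{active} if
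$c_j(z)>0$. For inactive $j$, \eqref{eq:dv} reads
$\nabla_{v_j}H=\theta\lambda u_j$. Therefore
\begin{equation}\label{eq:off}
 \sum_{j\text{ inactive}}\norm{u_j}^2\le\delta^2\le\tfrac12.
\end{equation}

\emph{Step 3: the active blocks give a compatible coefficient.} Put
\[
 a=\tfrac12\sum_{j\text{ active}}\norm{u_j}^2\cos(s(z)-s_j).
\]
For active $j$ we have $\alpha(z)\cos(s-s_j)>\frac12$. So each cosine in the
sum has the sign of $\alpha(z)$ and absolute value above $\frac12$. In
particular $a\,\alpha(z)\ge0$, and the sum is empty if $\alpha(z)=0$.

Now let $|\alpha(z)|=1$. Choose $j$ so that, modulo $2\pi$, $s-s_j$ is within
$\pi/J$ of $0$ if $\alpha(z)=1$, and within $\pi/J$ of $\pi$ if
$\alpha(z)=-1$. Then $c_j(z)=1$ and $|m_j(z)|\le\pi/J\le c_0\theta/2$. If
$\norm u\le1$, then $\tau=0$, and \eqref{eq:du} and Lemma~\ref{lem:field}
give
\[
 \eta\ge\norm{\theta G(v_j)+m_j(z)u_j}\ge c_0\theta/2,
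\]
contrary to~\eqref{eq:eta}. So $\norm u>1$. By~\eqref{eq:off}, the active
blocks have total squared norm at least $\frac12$, and $|a|\ge\frac18$. Thus
$a$ is compatible with $z$.

\emph{Step 4: the gradient in $z$ is large.} For active $j$, $\psi=1$ near
$z$, so $\nabla m_j=\cos(s-s_j)\nabla s$. Hence
\[
 \nabla_zH=\nabla U+a\nabla s
 +\theta\sum_{j=1}^J\ip{u_j}{K(v_j)}\nabla c_j
 +\tfrac12\sum_{j\text{ inactive}}\norm{u_j}^2\nabla m_j.
\]
By Cauchy--Schwarz and~\eqref{eq:theta}, the third term has norm at most
$\theta C_*^2\sqrt J\norm u\le c_0/4$. By~\eqref{eq:off} and~\eqref{eq:eta},
the fourth has norm at most $c_0/8$. Lemma~\ref{lem:field} now gives
$\norm{\nabla_zH}\ge5c_0/8>\eta/R$. Since $\sigma=0$, this is a
contradiction.
\end{proof}

\section{Normalization and arbitrary domains}\label{app:normal}

Let $d\ge(J+1)(2n+1)$. Split $x=(x',x'')$ and $y=(y',y'')$ in $\R^d$, with
$x'\in\E^{J+1}$ and $y'\in\E^J$; the other coordinates are padding. The map
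$\zeta(w)=\chi(\norm w)w$ is tame, has norm at most $2$, and is the identity
on the unit ball. Put
\[
 \xi(x)=10AR\,\zeta(x'),\qquad u(y)=10\,\zeta(y'),\qquad
 h(x,y)=H(\xi(x),u(y)).
\]
On $\{\norm\xi\le20AR,\ \norm u\le20\}$ the quantity $\lambda\norm\xi$ is
universally bounded. So each derivative of $H$ of order $k\ge1$ is bounded
there by a constant depending only on $k$. The chain rule gives
\[
 \norm{D^kh}\le B_kR^k\quad(k\ge1),\qquad\norm{\nabla^2_{yy}h}\le B_0,
\]
where each $B_k\ge1$ depends only on $k$.

Define $W(x)$ by $W(0)=0$ and
$\nabla W(x)=\bigl((1-\chi(10\norm{x'}))x',\,x''\bigr)$, and define $W(y)$ in
the same way. The function $W$ is convex, $\nabla W(x)-x$ is tame, and
$\norm{\nabla W(x)-x}\le\frac15$. Put $M=20B_1R$ and
\[
 \hat f=h+M\bigl(W(x)-W(y)\bigr),\qquad f=\hat f/Z,\qquad Z=A_pR^{p+1}.
\]
Here $A_p$, which depends only on $p$, is chosen so large that $M\le Z$,
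$\norm{\nabla f(0)}\le1$ and $\norm{D^kf}\le1$ for $2\le k\le p+1$. None of
these constants depends on the labels.

\begin{lemma}[Validity and stationarity transfer]\label{lem:transfer}
Let $\eps=\eta/Z$ and $C=B_0/\eta$. Then $f\in\cF_p(d,C\eps)$. If $X,Y$ are
closed convex sets containing $B^d$ and $\cR_f(x,y)\le\eps$, then some block
of $\xi(x)$ is terminal.
\end{lemma}
\begin{proof}
Convexity of $W$ gives $\nabla^2_{yy}f\preceq(B_0/Z)I=C\eps I$, which proves
the first claim.

Put $\mu=M/Z\le1$, so that $\eps<\mu/4$. We have $\nabla_xf=\mu(x+e)$ with
$\norm e\le\frac15+\frac1{20}=\frac14$. Hence
\begin{equation}\label{eq:step}
 \norm{x-\nabla_xf}\le(1-\mu)\norm x+\mu/4.
\end{equation}
Projection onto $X$ does not increase norms, since $0\in X$. So the
$x$-residual is at least $\mu(\norm x-\frac14)$, and therefore
$\norm x<\frac12$. Then~\eqref{eq:step} shows that
$x-\nabla_xf\in B^d\subseteq X$, so the $x$-residual equals
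$\norm{\nabla_xf}$. The same argument applies to $y$. Thus
$\norm x,\norm y<\frac12$ and $\norm{\nabla\hat f(x,y)}\le\eta$.

Near this point $\xi=10ARx'$ and $u=10y'$, so $\norm u<5$ and
\[
 \nabla_{x'}\hat f=10AR(\nabla_\xi H+\sigma\xi),\qquad
 \nabla_{y'}\hat f=10(\nabla_uH-\tau u),
\]
where
\[
 \sigma=\frac{M\bigl(1-\chi(\norm\xi/(AR))\bigr)}{(10AR)^2},\qquad
 \tau=\frac{M\bigl(1-\chi(\norm u)\bigr)}{100}.
\]
All hypotheses of Proposition~\ref{prop:core} hold.
\end{proof}

\section{Randomized lower bound}\label{app:random}

For an admissible prefix $\ell_1,\dots,\ell_k$, let $f^{(k)}$ be the function
built from that prefix with the same $n$ and $R$. For an inadmissible prefix,
put $f^{(k)}=0$. Say that $(x,y)$ \emph{hits} $\ell_t$ if one of the $2(J+1)$
registers of $\xi(x)$ is within $5\omega$ of $\ell_t$.

\begin{lemma}[Locality]\label{lem:local}
Let $\ell_1,\dots,\ell_N$ be admissible and $1\le k\le N$. If $(x,y)$ hits
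none of $\ell_k,\dots,\ell_N$, then $f^{(k)}=f^{(N)}$ near $(x,y)$.
\end{lemma}
\begin{proof}
Let $S_k$ be the parameter of $P_k$. The two smoothed curves, and all cutoffs
in $s$, agree for $s\le S_k-2\omega-1$. By uniqueness of tube coordinates,
the two versions of $U,K,c_j,m_j$ can differ only at points that lie in one
of the two tubes with $s>S_k-2\omega-1$.

Such a point is within $3\omega+7\le5\omega$ of $P_k$ or of an edge $t\ge k$.
It therefore has a register within $5\omega$ of some $\ell_t$ with $t\ge k$.
Formula~\eqref{eq:H} evaluates $U,K,c_j,m_j$ only at blocks of $\xi(x)$, and
hitting none of these labels is an open condition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $d_0=9(J+1)$ and $n=\lfloor(d/(J+1)-1)/2\rfloor$. Then $n\ge4$ and
$n\ge d/(3(J+1))$. Put
\[
 R=\Bigl(\frac{\eta}{A_p\eps}\Bigr)^{1/(p+1)},\qquad
 N=\lfloor R^{n/8}\rfloor.
\]
Choose $\eps_p\le\min\{(\eta/A_p)^2,24^{-p}\}$ so small that $R$ exceeds a
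sufficiently large universal constant whenever $\eps\le\eps_p$. Then
$R\ge\eps^{-1/(4p)}$, and
\[
 N\ge R^{n/16}\ge\eps^{-cd/p},\qquad c=\frac1{192(J+1)}.
\]
The algorithm thus makes at most $N-1$ queries. Add dummy queries if needed,
and regard its output as query $N$.

Draw the labels independently and uniformly from $RB^n$, independently of the
algorithm's seed. A segment in $RB^n$ is covered by $3R$ unit balls, so a new
label is within $\Lambda$ of it with probability at most $3R(2\Lambda/R)^n$.
There are at most $4N^3$ conditions in the definition of admissibility. Hence
the labels are inadmissible with probability at most $12N^3R(2\Lambda/R)^n$.

Consider a virtual run in which query $i$ is answered using $f^{(i)}$. In
this run, query $i$ depends only on the seed and on
$\ell_1,\dots,\ell_{i-1}$. It is therefore independent of $\ell_t$ for
$t\ge i$, and it hits that label with probability at most
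$2(J+1)(5\omega/R)^n$.

Let $\mathcal G$ be the event that the labels are admissible and that no
virtual query $i$ hits a label $\ell_t$ with $t\ge i$. Since
$N^3R\le R^{5n/8}$, a union bound gives
\[
 \Pr(\mathcal G^c)\le(2J+14)\bigl(2\Lambda R^{-3/8}\bigr)^n\le\tfrac1{10}
\]
once $R$ exceeds a universal constant.

On $\mathcal G$, Lemma~\ref{lem:local} and induction on $i$ show that the
virtual run coincides with the run on $f^{(N)}$, including derivatives of all
orders. The output does not hit $\ell_N$, so by Lemma~\ref{lem:transfer} it
is not $\eps$-stationary.

The labels are admissible with probability at least $9/10$. Conditionally on
admissibility, the algorithm therefore succeeds with probability at most
$1/9$. By averaging, some fixed admissible sequence has success probability
at most $1/9$ over the seed. Its function $f^{(N)}$ is the required instance.
\end{proof}

Together with Appendix~\ref{app:upper}, this proves Theorem~\ref{thm:main}.

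\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
Replace $\R^n$ by $\ell_2$, take $R=\Lambda$, and let $\ell_t$ be $R$ times
the $t$th unit vector for all $t\ge1$. These labels are admissible. The path
is now infinite, so we omit the cutoff factors that involve $S$, and we use
no padding.

The estimates in Appendices~\ref{app:path}--\ref{app:normal} do not involve
the dimension or the number of labels. Separation of the edges implies that
a small ball meets the tube only over a bounded parameter interval, so the
extensions by zero remain smooth. There are no terminal points. Hence
Lemma~\ref{lem:transfer}, with $X$ and $Y$ the whole spaces, gives
$\norm{\nabla\hat f}>\eta$ everywhere.

Both $h$ and $W(x)-\frac12\norm x^2$ are bounded and have bounded derivatives
of all orders. So $\hat f/M$ has the stated form.
\end{proof}

\end{document}
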